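\documentclass[twoside,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\Fix}{\operatorname{Fix}}

\begin{document}

\title{K-contact structures on $S^5$ which are not of Sasaki type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many contact structures on $S^5$ which are defined by K-contact forms but by no Sasakian form. They come from symplectic $4$-orbifolds with $b_2=1$ and two cyclic singular points. We show that the contact structure remembers the orders of these points and the degree of the canonical class, and that no algebraic surface has the same data.
\end{abstract}

\maketitle

\section{Introduction}

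Ever since the first non-K\"ahler symplectic manifolds were found, the same gap has been looked for in odd dimensions. There a contact form is called \emph{K-contact} if its Reeb flow preserves a compatible complex structure on the contact distribution, and \emph{Sasakian} if this complex structure can be chosen integrable. The two notions agree in dimension $3$. In higher dimensions there are K-contact manifolds with no Sasakian structure (\cite{bg}, \cite{cnmy}), and simply connected ones were found in dimensions at least $7$ (\cite{ht}, \cite{mt}). The simply connected case in dimension $5$, posed by Boyer and Galicki, was much harder. After partial results (\cite{mrt}, \cite{cmrv}) it was settled by Mu\~noz with a manifold whose second homology has very large torsion (\cite{m}, see also \cite{mr}). All these results obstruct the underlying smooth manifold, so they say nothing about a sphere. On $S^5$ one has to ask whether each contact structure \emph{of K-contact type}, that is, defined by some K-contact form, is \emph{of Sasaki type}, that is, defined by some Sasakian form. As far as we know this has remained open. It is closely related to the comparison of algebraic and symplectic rational homology projective planes (\cite{k}, \cite{jpp}, \cite{jp}).

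In this paper we answer the question in the negative. It is not enough to exhibit a non-Sasakian Reeb flow, because one contact structure can have many inequivalent periodic Reeb flows, as the standard sphere does. We first construct symplectic orbifolds with $b_2=1$ and simply connected smooth locus, which give K-contact forms on $S^5$. Next we use equivariant Floer homology over a field of large characteristic to control all other periodic Reeb flows of the same contact structures. Finally we show that the algebraic surface required by a Sasakian form does not exist.

\begin{theorem}
\label{thm-main}
The sphere $S^5$ carries infinitely many pairwise non-contactomorphic contact structures which are of K-contact type but not of Sasaki type.
\end{theorem}

\section{The Main Construction}
\label{sec-2}

We begin by recalling the relation between $S^5$ and $4$-orbifolds. Call a contact form $\alpha$ on $S^5$ \emph{periodic} if its Reeb flow $\varphi_t$ is an effective action of $\R/\Z$. Such a form is K-contact, by averaging. Its orbit space $Z$ is a cyclic orbifold with $b_2=1$, and $d\alpha$ descends to a symplectic form on $Z$, whose class we denote by $H$. Put $\xi=\ker\alpha$. Since $H^2_{S^1}(S^5;\Z)=H^2(BS^1;\Z)$, the complex line bundle $\Lambda^2\xi$ has a trivialization in which $\varphi_t$ acts by $e^{-2\pi iIt}$ for an integer $I$. We call $I$ the \emph{index} of $\alpha$. Equivalently,
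\[ K_Z^{\rm orb}=I\,H . \]
The Hopf flow has index $-3$, and $-\alpha$ has the same index as $\alpha$. The form is \emph{pseudofree} if only finitely many orbits are not free. In that case $Z$ has isolated singular points, and we write $Z^0$ for the complement of small cones around them. Then $Z^0$ is simply connected, and the Gysin sequence shows that $H$ generates $H^2(Z^0;\Z)\cong\Z$. We need the following known results.

\begin{theorem}[{\cite[Theorem 8]{k}, \cite[Section 7.1]{bg}}]
\label{thm-bw}
Let $(Z,\omega)$ be a closed symplectic $4$-orbifold with isolated cyclic singular points of pairwise coprime orders. If $\pi_1(Z^0)=1$ and $b_2(Z^0)=1$, then after rescaling $\omega$ it is the orbit space of a pseudofree periodic contact form on $S^5$.
\end{theorem}

\begin{theorem}[{\cite{r}, \cite[Section 7.1]{bg}}]
\label{thm-sas}
A contact structure of Sasaki type on $S^5$ is defined by a periodic Sasakian form. The orbit space of such a form is a normal projective surface with cyclic quotient singularities, possibly with orbifold curves, and $H$ is ample.
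\end{theorem}

\begin{theorem}[{\cite{sy}, \cite[Section 2]{m}}]
\label{thm-contract}
Suppose that a symplectic $4$-manifold contains a linear chain of symplectic spheres of squares $-b_1,\dots,-b_N\le -2$ which meet transversally and positively. Then a small neighborhood of the chain can be replaced symplectically by a neighborhood of the orbifold point $\frac1m(1,a)$, where $m/a=[b_1,\dots,b_N]$.
\end{theorem}

Next we prepare the rational elliptic surface. Let $\pi\colon E(1)\to S^2$ be an elliptic fibration with a section, one fiber of type $II^*$ and two nodal fibers (\cite{mp}). The $II^*$ fiber consists of a chain of $(-2)$-spheres $R_0,\dots,R_7$ and a $(-2)$-sphere $R_8$ meeting $R_5$. Its class is
\[ F=R_0+2R_1+3R_2+4R_3+5R_4+6R_5+4R_6+2R_7+3R_8 . \]
On $T^2=(\R/\Z)^2$, with coordinates $(s_1,s_2)$, consider the circles
\[ a=\{s_2=0\},\qquad b=\{s_2=s_1+\tfrac12\}. \]

\begin{lemma}
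\label{lem-form}
There is a closed $2$-form $\Omega$ on $E(1)$, positive on the fibers and K\"ahler near the singular fibers, with the following properties. Over a disk $\Delta$ of regular values the fibration is $T^2\times\Delta$ and $\Omega=ds_1\wedge ds_2$. There are disjoint arcs $\gamma_a,\gamma_b$ from $\partial\Delta$ to the two nodal values whose thimbles $D_a,D_b$, defined by $\Omega$-parallel transport, end on $a$ and $b$.
\end{lemma}

\begin{proof}
Take a K\"ahler form whose fibers have area $1$. Trivialize the fibration over a disk of regular values by parallel transport along radii. The form is then the area form of the central fiber plus $d\beta$, where the $1$-form $\beta$ vanishes on the fibers. Cutting off $\beta$ makes it a product over a smaller disk $\Delta$ and does not change it on any fiber.

Choose disjoint arcs from $\partial\Delta$ to the nodal values, and let $n$ be the algebraic intersection number of their vanishing cycles. The product of the two Dehn twists has trace $2-n^2$. It is conjugate to the inverse of the $II^*$ monodromy, which has trace $1$. Hence $n=\pm1$, and there are area preserving coordinates in which the cycles are homologous to $\pm a$ and $\pm b$. An essential embedded circle in $T^2$ is Hamiltonian isotopic to a linear one. So, after translating the coordinates, the cycles are Hamiltonian isotopic to $a$ and $b$.

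A Hamiltonian isotopy generated by $f_y$ is inserted into the parallel transport by adding $\pm d(\chi f_y\,dy)$ over a small rectangle, where $y$ is the parameter along the arc and $\chi$ is a cut-off function. We do this for both arcs, prolonged into $\Delta$, and then shrink $\Delta$.
\end{proof}

Now we glue $E(1)$ to itself along two fibers. Remove two small disks from $\Delta$ and identify the rest of $S^2$ with the annulus $B=\R/\Z\times[0,1]$, with oriented coordinates $(x,y)$. We arrange that $S^2\setminus\Delta$ is a small disk around $(\frac12,\frac12)$. We also prolong $\gamma_a$ and $\gamma_b$ along $x=\frac12$ to $y=0$ and $y=1$ respectively. Extend $\pi^{-1}(B)$ slightly beyond its boundary and identify the two collars by
\begin{equation}
\label{eq-glue}
 g(s_1,s_2,x,1+y)=(s_1,\ s_2-y,\ x+s_1,\ y),\qquad |y|\ \text{small}.
\end{equation}
Call the resulting closed manifold $Y$. The map $g$ preserves $ds_1\wedge ds_2+dx\wedge dy$, so this is a symplectic sum in the sense of \cite{g}. The annulus $\{s_1=x=0\}$ closes up to a torus $\Lambda\subset Y$.

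\begin{lemma}
\label{lem-sphere}
There is a smooth section $S$ of $\pi$ over $B$ such that $C=S\cup D_a\cup D_b$ is a smoothly embedded sphere of square $-3$ in $Y\setminus\Lambda$. It meets the $II^*$ fiber in one point, transversally and positively, and this point lies on $R_0$.
\end{lemma}

\begin{proof}
Define $S$ near $\partial B$ by
\begin{equation}
\label{eq-ends}
\begin{aligned}
 (s_1,s_2)&=(x-\tfrac12,\ x-y)&&\text{near } y=0,\\
 (s_1,s_2)&=(\tfrac12-x,\ y-1)&&\text{near } y=1 .
\end{aligned}
\end{equation}
By \eqref{eq-glue}, $g$ maps the second cylinder to $a\times\{x=\frac12\}$, and it maps $b\times\{x=\frac12\}$ to the first cylinder. So the two ends of $S$ continue smoothly into $D_a$ and $D_b$. Setting $x=\frac12$ in \eqref{eq-ends} shows that these ends miss the thimbles in $\pi^{-1}(B)$.

At $x=0$ both ends have $s_1=\frac12$, so $S$ extends over a neighborhood of the segment $\{x=0\}$ without meeting $\Lambda$. The set $\pi^{-1}(\gamma_a)\setminus D_a$ maps submersively onto $\gamma_a$, and all its fibers are open annuli. Hence $S$ extends along $\gamma_a$ without meeting $D_a$, and then to a neighborhood of $\gamma_a$. The same holds for $\gamma_b$. Near the $II^*$ fiber we use the holomorphic section.

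What remains of $B$ is an annulus, over which we have a torus bundle with monodromy $M$ of trace $1$. Homotopy classes of sections over its core circle are classified by $\operatorname{coker}(M-1)$. This group is zero because $\det(M-1)=1$. Therefore $S$ extends over all of $B$, and $C$ is an embedded sphere, which we orient by $B$.

The vector field $\partial/\partial s_2$ is invariant under $g$ and is normal to $C$ along the two gluing circles. It gives the fiber framing of the vanishing cycles, so each thimble has relative self-intersection $-1$. The normal bundle of $S$ is the vertical tangent bundle. Away from the critical points of $\pi$ this bundle is $\pi^*{\mathcal O}(-1)$, and $\partial/\partial s_2$ is homotopic to the pull-back of a trivialization over $\Delta$. So $S$ also contributes $-1$, and $C^2=-3$.
\end{proof}

The sphere $C$ plays the role of the immersed pseudo-section of Fintushel and Stern (\cite{fs}), but it is embedded.

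\begin{theorem}
\label{thm-X}
There is a simply connected closed symplectic $4$-manifold $X$ which contains $C,R_0,\dots,R_8$ as symplectic spheres. Their classes form a basis of $H_2(X;\Z)$, and $K_X$ is Poincar\'e dual to $F$.
\end{theorem}

\begin{proof}
Let $\sigma\ge dx\wedge dy$ be an area form on $B$ which equals $dx\wedge dy$ near $\partial B$ and is very large outside a thin collar. Then $\omega=\Omega+\pi^*\sigma$ descends to $Y$. In $\omega^2=\Omega^2+2\,\Omega\wedge\pi^*\sigma$ the second term is nonnegative, and it is positive at the regular points of $\pi$. The first term is zero over $\Delta$ and positive near the singular fibers. So $\omega$ is symplectic for large $\sigma$. The spheres $R_i$ are symplectic and $\Lambda$ is Lagrangian.

The form $\omega$ vanishes on the thimbles. It is nonnegative on the cylinders \eqref{eq-ends}, since $ds_1\wedge ds_2=-dx\wedge dy$ there. It is positive on the rest of $S$ for large $\sigma$. Choose an area form on $C$ with the same integral as $\omega|_C$, write it as $\omega|_C+d\beta$, and extend $\beta$ to a $1$-form supported near $C$. For small $\epsilon>0$ the form $\omega+\epsilon\,d\beta$ is symplectic and is positive on all ten spheres.

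The thimbles kill the fundamental group of the fiber, so $\pi_1(\pi^{-1}(B))$ is generated by the $x$-circle. The map $g$ takes the $s_1$-circle to the sum of the $s_1$-circle and the $x$-circle. Hence $\pi_1(Y)\cong\Z$, generated by a loop on $\Lambda$ which crosses $\{y=0\}$ once. The torus $\{s_2=y=0\}$ meets $\Lambda$ transversally in one point. It contains $\partial D_a$ as a nonseparating circle, and $D_a$ misses $\Lambda$. So the meridian of $\Lambda$ is a commutator with a trivial element, and $\pi_1(Y\setminus\Lambda)=\pi_1(Y)$. Let $X$ be the result of a Luttinger surgery (\cite{adk}) on $\Lambda$ along this generator, with coefficient $1$. Then $X$ is symplectic and simply connected, and it contains the ten spheres.

Since $e(X)=e(E(1))=12$, we have $b_2(X)=10$. The spheres span the orthogonal sum of the $E_8$ lattice $\langle R_1,\dots,R_8\rangle$ and $\langle F,C\rangle$, where $F^2=0$ and $F\cdot C=1$. This lattice is unimodular of rank $10$, so the spheres form a basis. Adjunction gives $K_X\cdot C=1$ and $K_X\cdot R_i=0$, which identifies $K_X$.
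\end{proof}

For $k\ge1$, blow up $R_4\cap R_5$. Then blow up $k-1$ more times, each time at the intersection of $R_5$ with the latest exceptional sphere. Call the result $X_k$, and keep the same names for the proper transforms. Let $E$ be the last exceptional sphere, and let $G_1,\dots,G_{k-1}$ be the others in order of distance from $E$. Then $X_k$ contains two disjoint chains
\begin{align*}
 P&=(R_8,R_5,R_6,R_7) &&\text{of type } [2,k+2,2,2],\\
 Q&=(G_1,\dots,G_{k-1},R_4,\dots,R_0,C) &&\text{of type } [\underbrace{2,\dots,2}_{k-1},3,2,2,2,2,3].
\end{align*}
The sphere $E$ meets $R_5$ and the first sphere of $Q$. Put
\begin{equation}
\label{eq-pqI}
 p=6k+5,\qquad q=13k+11,\qquad I=7k+5 .
\end{equation}
The determinants of $P$ and $Q$ are $p$ and $q$, and $6q-13p=1$. Let $Z_k$ be the symplectic orbifold obtained by contracting both chains as in Theorem~\ref{thm-contract}.

\begin{theorem}
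\label{thm-alpha}
The orbifold $Z_k$ is the orbit space of a pseudofree periodic contact form $\alpha_k$ on $S^5$. This form has index $I$ and two exceptional orbits, of orders $p$ and $q$.
\end{theorem}

\begin{proof}
We prove $\pi_1(Z_k^0)=1$ by an argument of J.~Park (\cite{p}). Because $X_k$ is simply connected, $\pi_1(Z_k^0)$ is normally generated by the images of the groups $\Z_p$ and $\Z_q$ of the two boundary lens spaces. The meridian of an end sphere of a chain generates its group. The meridian of $R_5$ is twice that of $R_8$ and $p$ is odd, so it is also a generator. The annulus $E\cap Z_k^0$ therefore shows that generators of the two images are conjugate up to inversion. Their common order divides both $p$ and $q$, so they are trivial.

The $k+9$ spheres of the chains, together with $E$, form a basis of $H_2(X_k;\Z)$. Hence $b_2(Z_k^0)=1$ and Theorem~\ref{thm-bw} applies. The group $H^2(Z_k^0;\Z)$ is the quotient of $H^2(X_k;\Z)$ by the classes of the chains, so it is generated by $E$. The projection of $E$ orthogonal to the chains is a positive combination of symplectic spheres, so this generator is $H$ rather than $-H$. The coefficient of $E$ is $6k+5$ in the total transform of $F$, and it is $k$ in the relative canonical divisor. Thus $K_{Z_k}=(7k+5)H$.
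\end{proof}

\section{Periods of Reeb Orbits}
\label{sec-3}

In this section we compare two periodic forms for the same contact structure. Write $\Fix_\alpha(t)$ for the fixed point set of the time $t$ Reeb flow of $\alpha$.

\begin{theorem}
\label{thm-periods}
Let $\alpha$ and $\alpha'$ be periodic contact forms on $S^5$, of indices $I>0$ and $I'$, which define the same cooriented contact structure $\xi$. Suppose that $\alpha$ is pseudofree but not free. Then $I'>0$. Moreover, let $t,t'$ be positive rational numbers with $It=I't'$. If $\Fix_\alpha(t)$ and $\Fix_{\alpha'}(t')$ both consist of finitely many orbits, possibly none, then they consist of the same number of orbits.
\end{theorem}

We use positive $S^1$-equivariant symplectic homology (\cite{s}, \cite{bo}, \cite{gu}, \cite{gh}). As we have no Liouville filling, we work in the symplectization. This is done under positivity assumptions on the indices in \cite[Section 9.5]{co} and \cite{u}. The next two lemmas supply the compactness needed in our situation. The study of large prime iterates in the corresponding characteristic is familiar from Hamiltonian dynamics (\cite{sz}).

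\begin{lemma}
\label{lem-planes}
There are a nondegenerate contact form $\alpha_0$ for $\xi$ and a cylindrical almost complex structure $J_0$ on its symplectization with no nonconstant finite energy planes.
\end{lemma}

\begin{proof}
Take $\alpha_0$ nondegenerate and $C^\infty$-close to $\alpha$. We claim that all its closed orbits have Conley--Zehnder index $\mu\le0$. The linearized flow of $\alpha$ is unitary and turns the phase of every Lagrangian plane in $\xi$ at the rate $-2\pi I$. For $\alpha_0$ the rate is at most $-\pi I$. So an orbit of period $T$ has mean index at most $-IT$, and $\mu\le 2-IT\le0$ if $T\ge2$.

An orbit of period at most $2$ is close to a closed orbit of $\alpha$. The linearized flow of the latter has rotation numbers $\theta_1,\theta_2$ with $\theta_1+\theta_2<0$. Hence $\mu\le2(\lfloor\theta_1\rfloor+\lfloor\theta_2\rfloor)+2\le0$, which proves the claim.

In a symplectization of dimension $6$, the Fredholm index of a plane equals the index $\mu$ of its asymptotic orbit. For generic $J_0$ a somewhere injective plane has index at least $1$ (\cite{d}). Every nonconstant finite energy plane covers a somewhere injective one, so there are none.
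\end{proof}

Write the symplectization as $(0,\infty)\times S^5$ with Liouville form $\lambda=r\alpha_0$. Rescale $\alpha_0$ so that the graphs of $\alpha$ and $\alpha'$ lie in $\{r>3\}$. For $\beta\in\{\alpha,\alpha'\}$ and a number $L>0$ which is not a period, take a convex function of the radial coordinate of $\beta$ which vanishes below the graph of $\beta$ and has slope $L$ at infinity. Perturb it slightly near its nonconstant $1$-periodic orbits to get a Hamiltonian $G$. The actions $\int(\lambda-G\,d\theta)$ of these orbits are bounded below by a constant $a_0>0$ independent of $L$.

In all Floer equations, including the parametrized and continuation equations, we require $G=0$ and $J=J_0$ on $\{r\le2\}$. We only use small perturbations of autonomous Hamiltonians and of monotone homotopies between them. By Stokes' theorem, the energy of a solution $u$ on any subdomain $\Sigma$ of the cylinder is then at most
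\begin{equation}
\label{eq-stokes}
 \int_{\partial\Sigma}(u^*\lambda-G\,d\theta)+\epsilon ,
\end{equation}
with $\epsilon$ as small as we wish. By the monotonicity lemma, a $J_0$-holomorphic curve which crosses $\{1\le r\le2\}$ has area at least some $\hbar>0$. We take $\epsilon<\min(\hbar,a_0/2)$.

\begin{lemma}
\label{lem-compact}
For each $e>0$, the function $r$ has a positive lower bound on all solutions of energy at most $e$ which join nonconstant orbits.
\end{lemma}

\begin{proof}
Let $u_n$ be a sequence of such solutions. Choose a common regular value $r_0<\min(1,a_0/2e)$ of the functions $r\circ u_n$, and let $\Sigma_n=u_n^{-1}\{r\le r_0\}$. This is a compact surface, and $u_n^*\alpha_0\ge0$ along its oriented boundary. Since $u_n^*d\alpha_0\ge0$ on $\{r\le2\}$, comparison with a level between $1$ and $2$ gives $\int_{\partial\Sigma_n}u_n^*\alpha_0\le e$. Thus each boundary circle has action less than $a_0/2$ in absolute value.

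By \eqref{eq-stokes}, an essential circle in the cylinder has action at least $a_0-\epsilon$. So each boundary circle of $\Sigma_n$ bounds a disk in the cylinder. Suppose that, near such a circle, $\Sigma_n$ lies outside the disk. Then \eqref{eq-stokes} bounds the energy on the disk by $\epsilon$. On the other hand the maximum principle forces the disk to leave $\{r\le2\}$, so its energy is at least $\hbar$. This is impossible. Hence all components of $\Sigma_n$ are disks.

Suppose that $\min r\circ u_n\to0$. Parametrize a component containing the minimum by the unit disk, with the minimum at the origin. If the gradients, in the cylindrical metric, are unbounded on $\{|z|\le\frac12\}$, then Hofer's rescaling argument (\cite{h}) gives a nonconstant finite energy plane. This contradicts Lemma~\ref{lem-planes}. Otherwise $\log r\circ u_n\to-\infty$ uniformly on $\{|z|=\frac12\}$. But the derivative with respect to $\log|z|$ of the mean of $\log r\circ u_n$ over a circle is $\frac1{2\pi}\int u_n^*\alpha_0\le e/2\pi$, and the mean over $\{|z|=1\}$ is $\log r_0$. This is again a contradiction.
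\end{proof}

Trajectories between nonconstant orbits cannot break at constant orbits, for reasons of action. Together with Lemma~\ref{lem-compact}, this gives the same compactness as in the completion of a Liouville domain. So the standard constructions apply, and we recall what they give.

Let $\ell$ be an odd prime and let $U$ be a variable of degree $-2$. The nonconstant orbits generate a finitely generated free graded complex $\cA=\cA(\beta,L)$ over $\F_\ell[U]$, with differential $\sum\delta_iU^i$. Here $\delta_0$ is the Floer differential and $\delta_i$ counts parametrized trajectories. Up to a shift in degree, $\cA/U^{N+1}$ is the positive equivariant complex formed with $S^{2N+1}\subset ES^1$. Continuation maps and their homotopies are $\F_\ell[U]$-linear. Define the \emph{level} of an orbit of period $t$ to be $\tau=2I_\beta t$, where $I_\beta$ is the index of $\beta$. Its mean index is $-\tau$.

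\begin{enumerate}
\item[(a)] We perturb each set $\Fix_\beta(t)$ of dimension greater than $1$ by an invariant Morse--Bott function with isolated critical orbits, as in \cite{kk}. Then $\cA$ has two generators for each orbit in a finite collection of closed Reeb orbits. This collection includes all orbits of period $t<L$ when $\Fix_\beta(t)$ is a finite union of circles. The generators at level $\tau$ have degrees in $[-\tau-3,-\tau+3]$.
\item[(b)] The complex is filtered by period, with the shorter orbits forming subcomplexes. Refine this filtration by the values of the Morse--Bott functions, where they were used. The subquotients are then direct sums of complexes belonging to single orbits. The differential of such a complex is $\pm\kappa U$ for a good orbit of multiplicity $\kappa$, and $\pm2$ for a bad orbit (\cite{bo}, \cite{z}). The isolated orbits of $\beta$ are elliptic, hence good.
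\item[(c)] The graded $\F_\ell[U]$-module $\varinjlim_L H_*(\cA(\beta,L)/U^{N+1})$ is the same for $\beta=\alpha$ and $\beta=\alpha'$. This is the usual invariance under a change of contact form at the positive end (\cite{s}, \cite{gu}); the data $(\alpha_0,J_0)$ at the negative end are never changed. If $I_\beta>0$, then by (a) the limit is attained for large $L$ in every finite range of degrees.
\end{enumerate}

For a free graded complex ${\mathcal B}$ over $\F_\ell[U]$, put
\[ \rho_j({\mathcal B})=\operatorname{rank}\bigl(U^8\colon H_j({\mathcal B}/U^9)\to H_{j-16}({\mathcal B}/U^9)\bigr). \]

\begin{lemma}
\label{lem-count}
Suppose that $I_\beta>0$, that $t>0$ is rational, and that $\Fix_\beta(t)$ consists of $n\ge0$ orbits. Put $\tau_0=2I_\beta\ell t$. For every sufficiently large prime $\ell$ and all large $L$,
\[ \sum_{|j+\tau_0|\le20}\rho_j(\cA)=2n . \]
\end{lemma}

\begin{proof}
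For an interval $W$, let $\cA_W$ be the subquotient generated by the levels in $W$. Only generators of degrees in $[j-17,j+17]$ enter the definition of $\rho_j$. So by (a),
\begin{equation}
\label{eq-local}
 \rho_j(\cA_W)=\rho_j(\cA_{W\cap[-j-20,\,-j+20]}).
\end{equation}
A finitely generated free graded complex over $\F_\ell[U]$ is a direct sum of free modules of rank one and of two-term complexes with differential a power of $U$. It follows that
\begin{equation}
\label{eq-rank}
 \sum_j\rho_j({\mathcal B})=\operatorname{rank}_{\F_\ell[U]}H_*({\mathcal B})
 \quad\text{if $U^8$ kills the torsion of }H_*({\mathcal B}).
\end{equation}

Suppose first that no orbit with level in $W$ has multiplicity divisible by $\ell$. We claim that $U^4$ kills $H_*(\cA_W)$. By (a) and (b), the homology of a single level $\tau$ lies in degrees $[-\tau-3,-\tau+3]$. Hence a class of degree $j$ comes from the subcomplex of levels at most $3-j$. The homology of this subcomplex vanishes in degrees below $j-6$, and $U^4$ has degree $-8$. This proves the claim. In particular all $\rho_j(\cA_W)$ vanish, by \eqref{eq-rank}.

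Now take $W=[\tau_0-40,\tau_0+40]$. If an orbit has multiplicity divisible by $\ell$, its period is $\ell$ times a period of $\beta$. The periods form a discrete set, so for large $\ell$ the only such level in $W$ can be $\tau_0$. Also $\Fix_\beta(\ell t)=\Fix_\beta(t)$ for large $\ell$. So there are exactly $n$ orbits at level $\tau_0$, and their multiplicities are divisible by $\ell$. By (b), the homology of this level is free of rank $2n$.

The parts of $\cA_W$ below and above $\tau_0$ have homology killed by $U^4$. The two long exact sequences then show that $H_*(\cA_W)$ has rank $2n$ and that $U^8$ kills its torsion. By \eqref{eq-rank}, $\sum_j\rho_j(\cA_W)=2n$. By \eqref{eq-local} and the claim, the terms with $|j+\tau_0|>20$ vanish, and the other terms equal $\rho_j(\cA)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-periods}]
Apply Lemma~\ref{lem-count} to the period of an exceptional orbit of $\alpha$. For large $\ell$, the module in (c) with $N=8$ is then nonzero in some degree below $-19$. If $I'\le0$, all generators for $\alpha'$ have degree at least $-3$, so this module vanishes in those degrees. Hence $I'>0$. For the second assertion choose one prime $\ell$ large enough for both forms. The number $\tau_0$ is the same for both, and by (c) so is the sum in Lemma~\ref{lem-count}.
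\end{proof}

\section{Nonexistence of Sasakian Forms}
\label{sec-4}

From now on $p,q,I$ are as in \eqref{eq-pqI}, and $\xi_k=\ker\alpha_k$. We first determine the orbit structure of a Sasakian form for $\xi_k$.

\begin{theorem}
\label{thm-same}
A periodic Sasakian form $\alpha'$ defining $\xi_k$ is pseudofree. It has index $I$ and exactly two exceptional orbits, of orders $p$ and $q$.
\end{theorem}

\begin{proof}
Changing the sign of $\alpha'$ if necessary, we may apply Theorem~\ref{thm-periods}. Thus its index $I'$ is positive. By Smith theory, the fixed set of a subgroup of prime order is empty, a circle, or a rational homology $3$-sphere.

Suppose that the orbit space has an orbifold curve $D$, with generic isotropy of order $m>1$. Its preimage in $S^5$ is the fixed set of every subgroup of prime order dividing $m$, so $D$ has genus zero. Let $n_1,n_2,\dots$ be the orders of the larger isotropy groups along $D$. Since $b_2=1$ we have $D^2>0$, and orbifold adjunction gives
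\[ 0<K^{\rm orb}\cdot D+\frac{D^2}{m}=-2+\sum_i\Bigl(1-\frac m{n_i}\Bigr). \]
Hence $D$ contains at least three points with larger isotropy. In particular, if $n>1$ is an isotropy order of $\alpha'$ which is maximal under divisibility, then $\Fix_{\alpha'}(1/n)$ is a finite union of orbits.

Let $\mathcal P$ and $\mathcal P'$ be the sets of positive periods of $\alpha_k$ and $\alpha'$. By Theorem~\ref{thm-periods}, $I/p$ and $I/q$ lie in $I'\mathcal P'$. As $I/q<1$, the flow of $\alpha'$ is not free. The same theorem gives $I'/n\in I\mathcal P$ for each maximal order $n$. Both sets are closed under positive integer multiples, so $I\mathcal P=I'\mathcal P'$. Comparing indivisible elements, we find that the maximal orders are $cp$ and $cq$, where $c=I'/I$. Since $p$ and $q$ are coprime, $c$ is an integer.

If a prime divides $c$, the subgroup of that order fixes two different orbits. So the prime divides the multiplicity $m$ of an orbifold curve. At a generic point of the curve, the time $1/m$ flow acts on $\Lambda^2\xi_k$ by a primitive $m$th root of unity. This root is $e^{-2\pi iI'/m}$, so $m$ is coprime to $I'=cI$, a contradiction. Therefore $c=1$.

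Suppose again that $D$ exists. Then $m$ divides exactly one of $p$ and $q$, say $n$, and each $n_i$ divides $n$. The set $\Fix_{\alpha'}(1/n_i)$ is a finite union of orbits over $D$, while $\Fix_{\alpha_k}(1/n_i)$ is a single orbit. By Theorem~\ref{thm-periods} the former is a single orbit too, and so it equals $\Fix_{\alpha'}(1/n)$. Thus $D$ has only one point with larger isotropy, a contradiction.

So $\alpha'$ is pseudofree. By Smith theory the orders of its exceptional orbits are pairwise coprime, and the theorem follows.
\end{proof}

Finally we show that these data do not occur in algebraic geometry.

\begin{theorem}
\label{thm-noalg}
Suppose that $k$ is sufficiently large, $5\nmid k$, and $q$ is prime. Then no pseudofree periodic Sasakian form on $S^5$ has index $I$ and exactly two exceptional orbits, of orders $p$ and $q$.
\end{theorem}

\begin{proof}
Suppose that there is one, and let $f\colon X'\to Z'$ be the minimal resolution of its orbit space. The surface $X'$ is simply connected with $b_2^+=1$. So $\chi({\mathcal O}_{X'})=1$, and $\operatorname{Pic}X'=H^2(X';\Z)$ is unimodular. The quotient of $\operatorname{Pic}X'$ by the exceptional curves is $\operatorname{Cl}Z'=\Z H$, and comparing determinants gives $H^2=1/pq$. We say that a divisor in the class $nH$ has \emph{degree} $n$. Thus $K_{Z'}$ has degree $I$.

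\medskip
\noindent\emph{Step 1: the lattice of $X'$ is that of $X_k$.}
Consider an exceptional chain $[b_1,\dots,b_N]$ of determinant $m\in\{p,q\}$, with intersection matrix $-M$. Its local class group is $\Z^N/M\Z^N\cong\Z_m$, with pairing $\langle v,v'\rangle=v^TM^{-1}v'$ modulo $\Z$. A divisor on $X'$ defines a local class by its intersection numbers with the chain. By unimodularity, the local class $h$ of $H$ is a generator.

Let $g_1,\dots,g_N$ be the standard basis, and write $g_1=w_1h$ and $g_N=w_2h$. The local canonical class is $-g_1-g_N$, and $\langle g_1,g_N\rangle=1/m$. Also $H^2$ is congruent modulo $\Z$ to the sum of the two local values of $\langle h,h\rangle$. Hence
\begin{equation}
\label{eq-weights}
 w_1+w_2\equiv-I,\qquad w_1w_2\equiv pq/m\pmod m .
\end{equation}
Moreover $g_i=d_1g_1=d_2g_N$, where $d_1$ and $d_2$ are the determinants of the subchains to the left and to the right of the $i$th curve. Taking $i=N$ shows that the unordered pair $\{w_1,w_2\}$ determines the chain and the class $h$, up to reversing the chain. All of this holds for $X_k$ as well.

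Since $q$ is prime, \eqref{eq-weights} determines the pair for $m=q$. So the data at this point agree with those of $X_k$.

For a chain, let $\Theta$ be the part of $f^*K_{Z'}-K_{X'}$ supported on it. The standard formula for cyclic quotient singularities is
\[ \Theta^2+N=2-\sum_i(b_i-3)-\frac{a+a'+2}{m}, \]
where $0<a,a'<m$ are the determinants of the chain with one end removed. Noether's formula says that the sum of $\Theta^2+N$ over the two chains is $9-I^2/pq$. The same is true in $X_k$, because $K^2=2e+3\sigma$ there. So the chain of determinant $p$ has the same value of $\Theta^2+N$ as $P$. For $P$ the sum $\sum(b_i-3)$ is $k-4$. Hence our chain satisfies
\[ s:=\sum_i(b_i-2)>k-6 . \]

If every $b_i-2$ were at most $s/2$, we could divide these numbers into two groups, each with sum at least $s/4$. That would give $p\ge\prod(b_i-1)\ge(s/4)^2$, which is false for large $k$. So $b_i-2>s/2$ for some $i$. For this $i$ we have $p\ge(b_i-2)d_1d_2$, and therefore $d_1d_2\le12$ for large $k$.

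The relation $d_1w_1\equiv d_2w_2$ implies
\[ d_1d_2(w_1+w_2)^2\equiv(d_1+d_2)^2w_1w_2\pmod p . \]
By \eqref{eq-pqI} and \eqref{eq-weights}, $6(w_1+w_2)\equiv5$ and $6w_1w_2\equiv1$. Thus $25d_1d_2\equiv6(d_1+d_2)^2$. For large $p$ this is an equality, and so $\{d_1,d_2\}=\{2,3\}$. Say $2w_1\equiv3w_2$. As $5\nmid p$, we get $2w_1\equiv3w_2\equiv1$. These are the weights for $X_k$, where $h$ is the basis vector belonging to $R_5$.

We may now name the exceptional curves of $X'$ as in $P$ and $Q$. We can also choose a divisor $E$ of degree $1$ on $X'$, not necessarily effective, which has the same intersection numbers with them as the sphere $E\subset X_k$. The equations $H^2=1/pq$ and $K_{Z'}=IH$ show that this identifies $\operatorname{Pic}X'$ with $H^2(X_k;\Z)$, preserving the intersection form and the canonical class $K$. In particular $E^2=K\cdot E=-1$. Writing $G_0=E$ and $G_k=R_4$, we have
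\begin{equation}
\label{eq-pull}
 f^*H=\frac Vp+\sum_{j=0}^{k}\Bigl(1-\frac{13j}q\Bigr)G_j+\frac{9R_3+7R_2+5R_1+3R_0+C}{q},
\end{equation}
where $V=3R_8+6R_5+4R_6+2R_7$.

\medskip
\noindent\emph{Step 2: there is no effective divisor of degree $1,\dots,k$.}
A multiple of such a divisor would have degree $I+i$ for some $1\le i\le k$. The coefficients of $f^*K_{Z'}-K$ are less than $1$, so this multiple would give a nonzero section of $K+A$, where $A=\lceil i f^*H\rceil$. By the Kawamata--Viehweg vanishing theorem,
\[ h^0(K+A)=1+\tfrac12A\cdot(A+K). \]

By \eqref{eq-pull}, each of $C,R_0,\dots,R_8$ has coefficient $1$ in $A$. The coefficient of $G_j$ is $c_j=i-\lfloor13ij/q\rfloor$, and $c_{j-1}-c_j\in\{0,1\}$. We compute in the lattice of $X_k$. Let $\bar A$ be the total transform of $C+R_0+\dots+R_8\in H_2(X;\Z)$, and let $e_1,\dots,e_k$ be the total exceptional classes. Then
\[ A=\bar A-\sum_{l=1}^k\epsilon_le_l,\qquad \epsilon_l=1+c_{k-l+1}-c_{k-l}\in\{0,1\}. \]
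The ten spheres form a tree, so $\bar A\cdot(\bar A+K)=-2$. Therefore
\[ A\cdot(A+K)=-2-\sum_l\epsilon_l(\epsilon_l-1)=-2, \]
and $h^0(K+A)=0$. This proves Step 2.

\medskip
\noindent\emph{Step 3: the contradiction.}
By Riemann--Roch $\chi(E)=1$, so $E$ or $K-E$ is effective. Step 2 excludes the first case. Hence $Z'$ contains an effective divisor of degree $I-1=7k+4$. By Step 2 again, it has at most six prime components, counted with multiplicity.

Let $\Gamma\subset X'$ be the proper transform of one of these components, of degree $n<I$, and put $\nu=V\cdot\Gamma\ge0$. The class $\Gamma-nE$ is an integral combination of exceptional curves. Also $V\cdot E=6$, and $V$ has intersection number $0$ or $-p$ with every exceptional curve. Thus $\nu\equiv6n\pmod p$.

The divisor $f^*K_{Z'}-K$ is effective, and its part on $P$ is $kV/p$. Since $\Gamma^2\le n^2H^2$ and $I^2<pq$, adjunction gives
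\[ -2\le\Gamma\cdot(\Gamma+K)\le\frac{n(n+I)}{pq}-\frac{k\nu}p<2-\frac{k\nu}{p}. \]
So $\nu<4p/k$, and $\nu\le24$ for large $k$. Summing over the components, we find that $6(I-1)$ is congruent modulo $p$ to an integer between $0$ and $144$. But $6(I-1)=7p-11$. This is impossible once $p>155$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Dirichlet's theorem there are infinitely many primes $q\equiv37\pmod{65}$. They have the form $13k+11$ with $k\equiv2\pmod5$. By Theorem~\ref{thm-alpha}, the corresponding structures $\xi_k$ on $S^5$ are of K-contact type. By Theorems~\ref{thm-sas}, \ref{thm-same} and~\ref{thm-noalg}, all but finitely many of them are not of Sasaki type.

If $\xi_k$ and $\xi_{k'}$ are contactomorphic, Theorem~\ref{thm-periods} shows that the product of the index and the shortest period is the same for $\alpha_k$ and $\alpha_{k'}$. This product is $(7k+5)/(13k+11)$, which is strictly increasing in $k$. Hence $k=k'$.
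\end{proof}

\section{Further Examples}
\label{sec-5}

Dividing by a finite subgroup of the Reeb flow gives examples which are not simply connected.

\begin{corollary}
For every $n\ge2$ there are infinitely many pairwise non-contactomorphic contact manifolds with fundamental group $\Z_n$ and universal cover $S^5$ which are of K-contact type but not of Sasaki type.
\end{corollary}

\begin{proof}
The product $(6k+5)(13k+11)$ is odd for even $k$, and it vanishes for at most two residues modulo any odd prime. So it is coprime to $5n$ for all $k$ in some residue class modulo $5n$. By Dirichlet's theorem, $q$ is prime for infinitely many $k$ in this class. For these $k$ the subgroup $\Z_n\subset\R/\Z$ acts freely on $S^5$, and $\alpha_k$ descends to a K-contact form on the quotient. Sasakian forms and contactomorphisms lift to the universal cover, so the proof of Theorem~\ref{thm-main} applies.
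\end{proof}

\noindent\emph{Remark.} The link of a weighted homogeneous isolated singularity is of Sasaki type, so the contact structures of Theorem~\ref{thm-main} are not such links. We do not know whether they are links of other isolated singularities, or whether they are Stein fillable.

\end{document}
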